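# Projectivity of the moduli space of Calabi–Yau cones

Claude

*Autonomous unpublished manuscript*

**Abstract.** Odaka constructed a proper algebraic space parametrizing K-polystable Fano cones, that is, Calabi–Yau cones or singular Sasaki–Einstein spaces. He conjectured that its CM $\mathbb R$-line bundle is ample, so that the space is projective. We prove this in every dimension and for every Reeb vector, allowing also a boundary divisor. The proof uses non-proportional wall crossing: a small torus-invariant boundary turns an irregular K-polystable cone into a quasi-regular K-semistable one without changing the underlying variety.

We work over an algebraically closed field $k$ of characteristic zero.

## 1. Introduction

Over $\mathbb C$, a Fano cone with Reeb vector $\xi$ has a Ricci-flat Kähler cone metric exactly when it is K-polystable [CS, Li2]. Odaka [Od] proved that the stack $\mathcal M_V^{ss}(\xi)$ of $n$-dimensional K-semistable Fano cones of volume density $V$ has a proper good moduli space $M_V^{ss}(\xi)$. He showed that the CM $\mathbb R$-line bundle descends to this algebraic space, and conjectured that it is ample.

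**Previous results.** Li–Wang–Xu [LWX1] proved quasi-projectivity of the moduli space of Kähler–Einstein Fano manifolds. For log Fano pairs, Codogni–Patakfalvi [CP] proved that the CM line bundle is nef. Xu–Zhuang [XZ1], together with Liu–Xu–Zhuang [LXZ], proved that it is ample on the K-moduli space.

These results apply to *quasi-regular* cones, where $\xi$ generates a $\mathbb G_m$ and the quotient is a log Fano pair. For *irregular* cones I know of no earlier positivity theorem. One cannot simply approximate $\xi$ by rational vectors, because the cone is K-unstable for every Reeb vector not proportional to $\xi$.

**New results.** The definitions are recalled in §2.

**Theorem A.** *Let $\mathcal M$ be an algebraic stack of finite type with affine diagonal, carrying a family of log Fano cones with torus $T_0$ and Reeb vector $\xi$. Assume:*

- **(M1)** *All fibres over $k$-points are K-semistable, and the fibres over closed points are K-polystable.*
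- **(M2)** *Each isomorphism class of cones occurs at finitely many $k$-points. The automorphism group of a $k$-point is a finite-index subgroup of the automorphism group of its fibre.*
- **(M3)** *$\mathcal M$ has a proper good moduli space $M$.*

*Then the CM $\mathbb R$-line bundle descends to an ample $\mathbb R$-line bundle on $M$. In particular, $M$ is a projective scheme.*

By the main theorem of [Od], the stack $\mathcal M_V^{ss}(\xi)$ satisfies these hypotheses.

**Corollary (Odaka's projectivity conjecture).** *For all $n$, $V$ and $\xi$, the CM $\mathbb R$-line bundle on $M_V^{ss}(\xi)$ is ample, and $M_V^{ss}(\xi)$ is projective.*

Odaka also predicts a Weil–Petersson type metric on this space. That analytic statement is not addressed here.

The main tool is the following theorem.

**Theorem B.** *Let $(X,\Delta,\xi)$ be a K-polystable log Fano cone, and let $T$ be a maximal torus of its automorphism group. There is $\varepsilon_0>0$ with the following property. Let $D=c\operatorname{div}(f)$, where $c\in\mathbb Q_{\ge0}$ and $f$ is a regular $T$-eigenfunction, and assume $\operatorname{wt}_\xi(D)\le\varepsilon_0$. Then $(X,\Delta+D)$ is klt, and $(X,\Delta+D,\xi_D)$ is K-semistable for some Reeb vector $\xi_D$ of $T$.*

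**Method and credit.** The idea comes from the non-proportional wall crossing of Liu–Zhou [LZ]. They vary the coefficients of boundaries that need not be proportional to $-K_X$. Boundedness then gives a first chamber in which a K-polystable variety does not degenerate [LZ, Propositions 10.1 and 10.2]. Theorem B is a version of this for cones.

The freedom to choose the torus weight of $D$ *not* proportional to the canonical weight lets us make $\xi_D$ rational. Applying [CP] to the perturbed families bounds Harder–Narasimhan slopes from above in terms of the CM degree (§4). A vanishing theorem then bounds them from below (§5), and ampleness follows (§6).

Twisting by a maximal torus to control slopes is an idea of [XZ1]. Section 5 is in the spirit of the nef threshold estimates of [CP, XZ1], and §6 uses a variant of Kollár's ampleness lemma [Ko1].

## 2. Preliminaries

### 2.1. Cones

Let $T$ be a torus with character lattice $\Lambda$ and cocharacter lattice $N$. A *log Fano cone* is a klt pair $(X=\operatorname{Spec}R,\Delta)$ with an effective $T$-action, where $\Delta\geq0$ is a $T$-invariant $\mathbb Q$-divisor. Writing $R=\bigoplus_\alpha R_\alpha$, we require that $R_0=k$ and that the *Reeb cone*
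$$\sigma=\{\zeta\in N_{\mathbb R}:\langle\alpha,\zeta\rangle>0\text{ whenever }\alpha\ne0,\ R_\alpha\ne0\}$$
is nonempty. A *weight* is an $\alpha$ with $R_\alpha\neq0$. The weights generate the dual cone $\sigma^\vee$. Let $o$ be the vertex and $n=\dim X$. We assume $n\ge2$, the case $n=1$ being trivial. Isomorphisms and automorphisms of cones are torus-equivariant.

Fix $r$ such that $r\Delta$ is integral and $r(K_X+\Delta)$ is Cartier. The sheaf $\mathcal O_X(r(K_X+\Delta))$ has a homogeneous generator $\Omega$, whose weight we write as $r\kappa$.

Each $\zeta\in\sigma$ defines a valuation $\operatorname{wt}_\zeta(\sum f_\alpha)=\min_{f_\alpha\ne0}\langle\alpha,\zeta\rangle$. Its log discrepancy and volume are (see [CS, LX2])
$$A_{X,\Delta}(\operatorname{wt}_\zeta)=\langle\kappa,\zeta\rangle,\qquad V(\zeta)=\lim_{t\to0^+}t^n\sum_\alpha e^{-t\langle\alpha,\zeta\rangle}\dim R_\alpha .$$
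The function $V$ is positive, convex and homogeneous of degree $-n$ on $\sigma$. By rationality of the Hilbert series, it is a rational function over $\mathbb Q$ with no poles on $\sigma$. Put
$$\beta(\zeta)=-\frac{\nabla V(\zeta)}{nV(\zeta)}\in\Lambda_{\mathbb R}.$$
Then $\langle\beta(\zeta),\zeta\rangle=1$, and $\beta(\zeta)$ is rational when $\zeta$ is.

The normalized volume of a valuation $v$ centred at $o$ is $A_{X,\Delta}(v)^n\operatorname{vol}(v)$. Its infimum is the local volume $\widehat{\operatorname{vol}}(X,\Delta)>0$.

The triple $(X,\Delta,\xi)$ is *K-semistable* if $\operatorname{wt}_\xi$ attains this infimum. It is *K-polystable* if, in addition, every K-semistable central fibre of an equivariant special test configuration is isomorphic to it. These definitions agree with those using Futaki invariants [LX2, LWX2]. If $(X,\Delta,\xi)$ is K-semistable, differentiating $\langle\kappa,\zeta\rangle^nV(\zeta)$ at $\xi$ gives
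$$\kappa=\langle\kappa,\xi\rangle\,\beta(\xi).\tag{1}$$

### 2.2. Results used

**(F1) Izumi's inequality** [Li1, BL]. For a klt singularity $o\in(X,\Delta)$, there is $c>0$ such that $\operatorname{lct}_o(X,\Delta;\operatorname{div}f)\ge c/\operatorname{ord}_o f$ for all nonzero $f\in\mathfrak m_o$.

**(F2) Stable degeneration** [Bl, LX2, Xu, XZ2, XZ3]. A klt singularity $o\in(\operatorname{Spec}R,\Delta)$ has a minimizer $v$ of the normalized volume, unique up to scaling. The ring $\operatorname{gr}_vR$ is finitely generated. Its spectrum, with the degeneration of $\Delta$, is a K-semistable log Fano cone of the same local volume.

**(F3) Discreteness** [XZ4, Theorem 1.2]. For fixed dimension and a fixed finite set of coefficients, the local volumes of klt singularities accumulate only at $0$.

**(F4)** A quasi-regular log Fano cone is K-semistable if and only if its orbifold base is K-semistable [LX1]. K-semistability is open in $\mathbb Q$-Gorenstein families of log Fano pairs [BLX, Xu].

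**(F5) Semipositivity** [CP, Theorem 1.8]. Let $f:Y\to C$ be a flat morphism with connected fibres from a normal projective $n$-fold to a smooth curve. Let $\Gamma\ge0$ be a $\mathbb Q$-divisor with $-(K_{Y/C}+\Gamma)$ $\mathbb Q$-Cartier and $f$-ample. If the general geometric fibre is a K-semistable log Fano pair, then $(-K_{Y/C}-\Gamma)^n\le0$.

**(F6) Nakai–Moishezon criterion** [FM, Theorem 1.6]. An $\mathbb R$-line bundle $\lambda$ on a proper algebraic space is ample if $\lambda^{\dim P}\cdot P>0$ for every positive-dimensional integral closed subspace $P$. Here ample means a positive combination of ample line bundles.

**(F7) Slopes** [La, §6.4]. For vector bundles on a smooth projective curve of genus $g$, the slopes $\mu_{\max}$ and $\mu_{\min}$ are additive under tensor products. They are multiplied by $d$ under a cover of degree $d$. Moreover, $\mu_{\max}(\mathcal E)$ is the supremum of $\deg\mathcal L/d$ over line subbundles $\mathcal L$ of pullbacks of $\mathcal E$ by such covers. The dual statement holds for $\mu_{\min}$ and line bundle quotients. If $\mu_{\min}(\mathcal E)\ge2g$, then $\mathcal E$ is globally generated.

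For a log Fano cone with Reeb vector $\xi$, (F1) and the torus action give a constant $c_0$ such that
$$v(f)\le c_0\operatorname{wt}_\xi(f)\,A_{X,\Delta}(v)\tag{2}$$
for all homogeneous $f$ and all valuations $v$ on $X$ of finite log discrepancy. Taking $v=\operatorname{wt}_\zeta$ shows that $\kappa-\alpha/(c_0\langle\alpha,\xi\rangle)\in\sigma^\vee$ for every weight $\alpha\neq0$. Some weight is interior to $\sigma^\vee$, so
$$\kappa\in\operatorname{int}\sigma^\vee.\tag{3}$$

### 2.3. Families and the CM bundle

A *family of log Fano cones* over a connected base $S$ of finite type is a finite type morphism
$$\pi:\mathcal X=\operatorname{Spec}_S\mathcal R\to S,\qquad \mathcal R=\bigoplus_\alpha\mathcal R_\alpha,$$
together with a $T$-invariant relative Mumford divisor $r\Delta$. We require that the $\mathcal R_\alpha$ are vector bundles, that the fibres are log Fano cones, and that $\omega^{[r]}_{\mathcal X/S}(r\Delta)$ is invertible. By graded Nakayama,
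$$\pi_*\omega^{[r]}_{\mathcal X/S}(r\Delta)=\mathcal R\otimes\mathcal N$$
for a line bundle $\mathcal N$ on $S$, placed in weight $r\kappa$.

The next lemma is the analogue of [LZ, Proposition 8.3].

**Lemma 2.1.** *The classes $\det\mathcal R_\alpha$ span a finite-dimensional subspace $U\subset\operatorname{Pic}(S)_{\mathbb Q}$. For $\zeta\in\sigma$, the series $\sum_\alpha e^{-t\langle\alpha,\zeta\rangle}\det\mathcal R_\alpha$ converges in $U_{\mathbb R}$ for $t>0$ and is meromorphic at $t=0$. Its Laurent coefficients are rational functions of $\zeta$ with no poles on $\sigma$.*

*Proof.* Let $\mathcal E$ be a finite sum of pieces $\mathcal R_\alpha$, $\alpha\ne0$, that generates $\mathcal R$. The Koszul complex $\mathcal R\otimes\bigwedge^\bullet\mathcal E$ is exact in all but finitely many weights. Apply the ring homomorphism
$$(\operatorname{rk},\det):K_0(S)\to\mathbb Q\oplus\operatorname{Pic}(S)_{\mathbb Q},$$
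where the second summand has square zero. This gives $\sum_\alpha z^\alpha\det\mathcal R_\alpha=Q(z)/\Pi(z)^2$. Here $\Pi=\prod_\alpha(1-z^\alpha)^{\operatorname{rk}\mathcal E_\alpha}$, and $Q$ is a Laurent polynomial with coefficients in $\operatorname{Pic}(S)_{\mathbb Q}$. Now substitute $z^\alpha=e^{-t\langle\alpha,\zeta\rangle}$. ∎

Let $\mathcal W(\zeta)$ be the coefficient of $t^{-n-1}$. The *CM $\mathbb R$-line bundle* is
$$\lambda=\lambda_\xi=\frac1r\mathcal N-\frac{\langle\kappa,\xi\rangle}{nV(\xi)}\,\mathcal W(\xi).$$
It commutes with base change, and is unchanged by rescaling $\xi$ or enlarging the torus. When $S=C$ is a smooth projective curve, we write
$$a=\frac{\deg\mathcal N}{r},\qquad W=\deg\mathcal W,\qquad \bar\mu=\frac{W}{nV},\qquad \deg\lambda=a-\langle\kappa,\xi\rangle\bar\mu(\xi).$$
The function $\bar\mu$ is continuous and homogeneous of degree $-1$ on $\sigma$.

### 2.4. Quotients

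Consider a family over a smooth projective curve $C$, and let $\zeta\in\sigma\cap N$ be primitive. Put $\mathcal R_m=\bigoplus_{\langle\alpha,\zeta\rangle=m}\mathcal R_\alpha$ and
$$f:Y=\operatorname{Proj}_C\bigoplus_m\mathcal R_m\to C.$$
Then $Y$ is a normal projective $n$-fold, and $f$ is flat with normal connected fibres. Let $F$ be the class of a fibre.

The complement of the vertex section in $\mathcal X$ is a Seifert $\mathbb G_m$-bundle over $Y$, with projection $p$. By [Ko2], there is an $f$-ample $\mathbb Q$-Cartier divisor $L=\sum(p_i/q_i)E_i$, written in lowest terms, such that
$$\mathcal R_m=f_*\mathcal O_Y(\lfloor mL\rfloor),\qquad K_{\mathcal X}+\Delta=p^*(K_Y+\Gamma).$$
Here $\Gamma=\sum(1-1/q_i)E_i+\Delta_Y$ and $p^*\Delta_Y=\Delta$. In particular,
$$\lceil jL-\Gamma\rceil\le\lfloor jL\rfloor\quad\text{for all }j\in\mathbb Z.\tag{4}$$

The fibre $(Y_c,\Gamma|_{Y_c})$ is the orbifold base of the cone over $c$. Indeed, $\mathcal X\to C$ is smooth at codimension one points of fibres, and there the fixed loci of finite subgroups of $\mathbb G_m$ are smooth over $C$.

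The definition of $\mathcal N$ and asymptotic Riemann–Roch give
$$K_{Y/C}+\Gamma\equiv-\langle\kappa,\zeta\rangle L+aF,\qquad L^{n-1}\cdot F=V(\zeta),\qquad L^n=W(\zeta).\tag{5}$$
They also give $\mu(\mathcal R_m)/m\to\bar\mu(\zeta)$. None of these formulas uses the klt condition.

Riemann–Roch shows that the series of degrees in Lemma 2.1 has a pole of order at most $n+1$ for rational $\zeta$. By continuity of the Laurent coefficients, this holds for all $\zeta\in\sigma$. Thus
$$W(\zeta)=\lim_{t\to0^+}t^{n+1}\sum_\alpha e^{-t\langle\alpha,\zeta\rangle}\deg\mathcal R_\alpha.\tag{6}$$

*Remark.* By (5), the usual CM degree of $(Y,\Gamma,L)\to C$ is
$$(n-1)\langle\kappa,\zeta\rangle L^n+n(K_{Y/C}+\Gamma)\cdot L^{n-1}=nV(\zeta)\deg\lambda_\zeta .$$
So, up to a positive factor, $\lambda$ is numerically the unique continuous extension of the usual CM bundle to real Reeb vectors (compare [Od, Definition 2.22]). Ampleness depends only on the numerical class.

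## 3. The first chamber: proof of Theorem B

Let $T_0\subset T$ be the original torus of the cone, and put $\widehat V=\widehat{\operatorname{vol}}(X,\Delta)$. By (F3), we can choose $0<\varepsilon_0<1/c_0$ so that no $n$-dimensional klt singularity with coefficients in $\frac1r\mathbb Z$ has local volume in the interval
$$[(1-c_0\varepsilon_0)^n\widehat V,\ \widehat V).\tag{7}$$

Let $D$ be as in the theorem. By (2), $A_{X,\Delta+D}\ge(1-c_0\varepsilon_0)A_{X,\Delta}$. Hence $(X,\Delta+D)$ is klt, with local volume at least $(1-c_0\varepsilon_0)^n\widehat V$. Let $v$ be its minimizer, and let $(X_0=\operatorname{Spec}\operatorname{gr}_vR,\ \Delta_0+D_0)$ be the degeneration given by (F2). By uniqueness, $v$ is $T$-invariant.

**Step 1: this degeneration comes from a $T$-equivariant special test configuration.** Choose $T$-homogeneous $f_i\in\mathfrak m_o$ whose initial forms generate $\operatorname{gr}_vR$. They generate $R$, because each $R_\alpha$ is finite-dimensional.

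In the resulting embedding, the degenerations of $X$ and of the components of $\Delta+D$ are defined by initial ideals for the weight vector $(v(f_i))_i$. Gröbner fans are rational, so some positive integral weight vector gives the same initial ideals. It defines a $T$-equivariant test configuration $\mathcal X\to\mathbb A^1$ with central fibre $(X_0,\Delta_0+D_0)$. The total space is normal, since all fibres are.

The central fibre $X_0=\operatorname{div}(t)$ is irreducible and reduced. So $t^j\Omega$ generates $\omega^{[r]}_{\mathcal X/\mathbb A^1}(r\Delta_{\mathcal X})$ for some $j\in\mathbb Z$. By adjunction, $r(K_{X_0}+\Delta_0)$ is Cartier, with a generator of $T$-weight $r\kappa$. As $D_0\ge0$, the pair $(X_0,\Delta_0)$ is klt.

**Step 2: $(X_0,\Delta_0)\cong(X,\Delta)$.** These two cones have the same Hilbert function and the same $\kappa$. So $\operatorname{wt}_\xi$ has normalized volume $\widehat V$ on both, and
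$$\widehat V\ge\widehat{\operatorname{vol}}(X_0,\Delta_0)\ge\widehat{\operatorname{vol}}(X_0,\Delta_0+D_0)=\widehat{\operatorname{vol}}(X,\Delta+D)\ge(1-c_0\varepsilon_0)^n\widehat V .$$
By the choice of the interval (7), $\widehat{\operatorname{vol}}(X_0,\Delta_0)=\widehat V$. Hence $(X_0,\Delta_0,\xi)$ is K-semistable. By K-polystability, it is $T_0$-equivariantly isomorphic to $(X,\Delta,\xi)$.

**Step 3: $v$ comes from $T$.** By Step 2, the group of $T_0$-equivariant automorphisms of $(X_0,\Delta_0)$ has rank $\dim T$. The torus $T$ acts faithfully on $X_0$, so it is a maximal torus of this group.

The grading of $\operatorname{gr}_vR$ by the value group defines a torus action that preserves $\Delta_0$ and commutes with $T$. By maximality, it factors through $T$. Thus there is $\xi_D\in N_{\mathbb R}$ such that $v=\langle\alpha,\xi_D\rangle$ on $R_\alpha\setminus\{0\}$. Since $v$ is $T$-invariant and centred at $o$, we get $\xi_D\in\sigma$ and $v=\operatorname{wt}_{\xi_D}$. ∎

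**Corollary 3.1.** *In Theorem B, write $D=\sum c_i\operatorname{div}f_i$ with $f_i\in R_{\alpha_i}$ and $c_i\in\mathbb Q_{\ge0}$. Put $\kappa'=\kappa-\sum c_i\alpha_i$. If $\xi'\in\sigma$ and $\kappa'$ is a positive multiple of $\beta(\xi')$, then $(X,\Delta+D,\xi')$ is K-semistable.*

*Proof.* On $(X,\Delta+D)$, the normalized volume of $\operatorname{wt}_\zeta$ is $\langle\kappa',\zeta\rangle^nV(\zeta)$. Rescale $\xi_D$ so that $\langle\kappa',\xi_D-\xi'\rangle=0$. By convexity,
$$V(\xi_D)\ge V(\xi')+\langle\nabla V(\xi'),\xi_D-\xi'\rangle=V(\xi').$$
So $\operatorname{wt}_{\xi'}$ is also a minimizer. ∎

## 4. An upper bound for slopes

In §4 and §5, fix a K-polystable cone $(X,\Delta,\xi)$ and a maximal torus $T$ of its automorphism group. Normalize $\langle\kappa,\xi\rangle=1$, so that $\kappa=\beta(\xi)$ by (1).

An *$X$-family* is a family of log Fano cones with torus $T$ over a smooth projective curve $C$, together with a point $c_*\in C$ whose fibre is isomorphic to $(X,\Delta)$. No stability is assumed for the other fibres.

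**Proposition 4.1.** *There is $K>0$, depending only on the fixed cone, with the following property. Every $X$-family satisfies $\deg\lambda\ge0$ and*
$$\sum_i b_i\,\mu_{\max}(\mathcal R_{\alpha_i})\le a+K\deg\lambda$$
*for all weights $\alpha_i$ and real numbers $b_i\ge0$ with $\sum b_i\alpha_i=\kappa$.*

*Proof.* By (3), there is such a relation in which all $b_i>0$ and the $\alpha_i$ span $\Lambda_{\mathbb R}$. Taking convex combinations with it and passing to a limit, we may assume that the given relation has these properties.

Choose line subbundles $\mathcal L_i\subset\mathcal R_{\alpha_i}$ of degrees $d_i$. They define $T$-invariant effective Cartier divisors $\mathcal D_i\subset\mathcal X$ containing no fibre.

Fix a rational $\varepsilon$ with $0<\varepsilon<\min(1,\varepsilon_0)$. Recall that $\beta$ is continuous, takes rational values at rational points, and satisfies $\beta(\xi)=\kappa$. Since the $\alpha_i$ span, there are rational $\xi'$ arbitrarily close to $\xi$, and rational $c_i>0$ arbitrarily close to $\varepsilon b_i$, such that
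$$\kappa':=\kappa-\sum c_i\alpha_i=(1-\varepsilon)\beta(\xi').$$

Put $\mathcal D=\sum c_i\mathcal D_i$. The number $\operatorname{wt}_\xi(\mathcal D_{c_*})$ is close to $\varepsilon$, hence less than $\varepsilon_0$. By Corollary 3.1, the cone $(X,\Delta+\mathcal D_{c_*},\xi')$ is K-semistable.

For the pair $(\mathcal X,\Delta+\mathcal D)$, the invariants $\kappa$ and $a$ become $\kappa'$ and $a'=a-\sum c_id_i$. Form its quotient $(Y,\Gamma)\to C$ by the primitive vector $\zeta$ on the ray of $\xi'$. By (F4), the fibre over $c_*$ is K-semistable, and so is the general fibre. Then (F5) and (5) give
$$(\langle\kappa',\zeta\rangle L-a'F)^n\le0,$$
that is,
$$a'\ge\langle\kappa',\zeta\rangle\bar\mu(\zeta)=(1-\varepsilon)\bar\mu(\xi').$$
Let $\xi'\to\xi$ and $c_i\to\varepsilon b_i$. Since $\bar\mu(\xi)=a-\deg\lambda$, we obtain
$$\varepsilon\Big(\sum b_id_i-a\Big)\le(1-\varepsilon)\deg\lambda.\tag{8}$$

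Letting $\varepsilon\to0$ shows that $\deg\lambda\ge0$. Now fix $\varepsilon$ and put $K=(1-\varepsilon)/\varepsilon$. Inequality (8) holds on every finite cover of $C$. By (F7), we may therefore replace each $d_i$ by $\mu_{\max}(\mathcal R_{\alpha_i})$. ∎

For $\eta\in N$, the *twist* of a family by $\eta$ replaces $\mathcal R_\alpha$ with $\mathcal R_\alpha(-\langle\alpha,\eta\rangle c_*)$. The result is locally isomorphic over $C$ to the original family. Twisting replaces $a$ with $a-\langle\kappa,\eta\rangle$, and $\bar\mu(\xi)$ with $\bar\mu(\xi)-\langle\beta(\xi),\eta\rangle$. So it preserves $\deg\lambda$.

A *modification of degree $d$* is a base change of degree $d$ followed by a twist.

**Corollary 4.2.** *Given an $X$-family and a real number $\ell_0>\deg\lambda$, there is a modification, of some degree $d$, that satisfies the following with $\ell=d\ell_0$:*
$$\mu_{\max}(\mathcal R_\alpha)\le0\ \text{ for all weights }\alpha,\qquad -K\ell\le a\le\ell,\qquad \bar\mu(\xi)\ge-(K+1)\ell.\tag{9}$$

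*Proof.* For $x\in\sigma^\vee$, put
$$\Phi(x)=\sup\Big\{\sum b_i\mu_{\max}(\mathcal R_{\alpha_i}):b_i\ge0,\ \sum b_i\alpha_i=x\Big\}.$$
This function is superadditive, positively homogeneous and never $-\infty$. By Proposition 4.1 it is finite at the interior point $\kappa$, so it is finite everywhere. A supporting linear function at $\kappa$ gives $\eta\in N_{\mathbb R}$ with
$$\mu_{\max}(\mathcal R_\alpha)\le\langle\alpha,\eta\rangle\ \text{ for all weights }\alpha,\qquad \langle\kappa,\eta\rangle=\Phi(\kappa)<a+K\ell_0 .$$

Adding a small element of $\sigma$ makes $\eta$ rational and preserves both inequalities. Choose $d$ with $d\eta\in N$, take a cover of degree $d$, and twist by $d\eta$.

The new family has $\mu_{\max}(\mathcal R_\alpha)\le0$, $a\ge-K\ell$ and $\deg\lambda<\ell$. By (6), $\bar\mu(\xi)\le0$. The other two inequalities follow from $a=\bar\mu(\xi)+\deg\lambda$. ∎

## 5. A lower bound for slopes

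**Lemma 5.1.** *Let $(Y_0,\Gamma_0)$ be a projective klt pair of dimension $d\ge1$, let $L_0$ be an ample $\mathbb Q$-divisor, and let $s_0>0$. There is $\theta\in(0,1)$ such that the following holds for all sufficiently divisible $m$. If $U\subset H^0(mL_0)$ has codimension at most $\theta h^0(mL_0)$ and base ideal $\mathfrak b$, then $(Y_0,\Gamma_0;\mathfrak b^{s_0/m})$ is klt.*

*Proof.* Choose a finite morphism $\phi:Y_0\to\mathbb P^d$ with $\phi^*\mathcal O(1)=\mathcal O(m_0L_0)$. Write $K_{Y_0}+\Gamma_0=\phi^*K_{\mathbb P^d}+\Xi$. The divisor $\Xi$ is effective and $\mathbb Q$-Cartier, so its log canonical threshold is positive. Hence there is $c_1$ such that every divisorial valuation $v$, with restriction $v'$ to $k(\mathbb P^d)$, satisfies
$$A_{\mathbb P^d}(v')=A_{Y_0,\Gamma_0}(v)+v(\Xi)\le c_1A_{Y_0,\Gamma_0}(v).$$
Choose $\rho\in(0,1)$ with $s_0\rho c_1<1$. Then choose $\theta\in(0,1)$ with $\theta h^0(m_0m'L_0)<(\rho m')^d/d!$ for all $m'\ge1$.

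Let $m=m_0m'$. Given $v$, choose a closed point $y$ in the closure of the centre of $v'$. The forms of degree $m'$ with multiplicity greater than $\rho m'$ at $y$ have codimension at least $(\rho m')^d/d!$. So $U$ contains $\phi^*h$ for some form $h$ with $\operatorname{mult}_yh\le\rho m'$.

On a smooth variety, $\operatorname{lct}_y(h)\ge1/\operatorname{mult}_yh$. Therefore
$$v(\mathfrak b)\le v'(h)\le\rho m'c_1A_{Y_0,\Gamma_0}(v)<\frac m{s_0}A_{Y_0,\Gamma_0}(v).\qquad∎$$

**Proposition 5.2.** *For each weight $\alpha$ there is a constant $K_\alpha$, depending only on $\alpha$ and the fixed cone, with the following property. Every $X$-family satisfying (9) for some $\ell>0$ has*
$$\mu_{\min}(\mathcal R_\alpha)\ge-K_\alpha\ell .$$

*Proof.* Fix a primitive $\zeta\in\sigma\cap N$ and $t_0>0$ with $t_0\zeta-\xi\in\sigma$. All graded pieces of $\mathcal R$ have nonpositive degree, so (6) gives $W(t_0\zeta)\ge W(\xi)$. Hence
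$$\bar\mu(\zeta)\ge-K'\ell,\qquad K'=(K+1)\,t_0^{n+1}V(\xi)/V(\zeta).$$

Form the quotient $f:(Y,\Gamma,L)\to C$ by $\zeta$. Put $j=\langle\alpha,\zeta\rangle$ and $s_0=j+\langle\kappa,\zeta\rangle$. Let $\theta$ be given by Lemma 5.1 for $s_0$ and the fibre over $c_*$; it does not depend on the family. Put $u=2K'\ell/\theta$.

**Step 1: an auxiliary boundary.** Let $m$ be large and sufficiently divisible. Then $\mu(\mathcal R_m)\ge-2K'\ell m$ and $\mu_{\max}(\mathcal R_m)\le0$. Let $\mathcal V\subset\mathcal R_m$ be the part of the Harder–Narasimhan filtration with slopes at least $-um$. Then
$$-2K'\ell m\operatorname{rk}\mathcal R_m\le\deg\mathcal R_m\le-um\operatorname{rk}(\mathcal R_m/\mathcal V),$$
so $\mathcal V$ has corank at most $\theta\operatorname{rk}\mathcal R_m$.

Put $w=\lceil um\rceil+2g(C)$. By (F7), $\mathcal V(wc_*)$ is globally generated. Its sections give a subsystem of $|mL+wF|$ whose restriction to $Y_{c_*}$ is $\mathcal V|_{c_*}$.

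For rational $s\in(0,s_0)$, let $\Theta$ be $s/m$ times the average of sufficiently many general members of this system. Then
$$\Theta\equiv sL+(sw/m)F .$$
By Lemma 5.1, Bertini's theorem and inversion of adjunction, $(Y,\Gamma+\Theta)$ is klt over a neighbourhood of $c_*$.

**Step 2: vanishing.** Suppose that $\mathcal R_j$ has a line bundle quotient $\mathcal O_C(Q)$ with $\deg Q<-a-s_0w/m$. By (5),
$$P:=jL-(K_{Y/C}+\Gamma)-\Theta-f^*Q\equiv(s_0-s)L-(a+sw/m+\deg Q)F .$$
Since $L$ is $f$-ample, $P$ is ample when $s$ is close enough to $s_0$.

Take a log resolution $\nu:Y'\to Y$ of all these divisors. Put $f'=f\circ\nu$ and
$$J=\lceil\nu^*(jL)+K_{Y'}-\nu^*(K_Y+\Gamma+\Theta)\rceil,\qquad\mathcal F=f'_*\mathcal O_{Y'}(J).$$
By (4), $\nu_*J\le\lfloor jL\rfloor$, so $\mathcal F\subset\mathcal R_j$.

This inclusion is an equality near $c_*$. Indeed, there all coefficients of $K_{Y'}-\nu^*(K_Y+\Gamma+\Theta)$ exceed $-1$. So $\operatorname{div}h+jL\ge0$ implies $\operatorname{div}h+J\ge0$.

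We have $J+f'^*(K_C-Q)=K_{Y'}+\lceil\nu^*P\rceil$. Kawamata–Viehweg vanishing and the Leray spectral sequence give $H^1(C,\mathcal F(K_C-Q))=0$. By Serre duality, $\operatorname{Hom}(\mathcal F,\mathcal O_C(Q))=0$. This is a contradiction, because the composite $\mathcal F\subset\mathcal R_j\to\mathcal O_C(Q)$ is nonzero.

**Step 3: conclusion.** Letting $m\to\infty$, every line bundle quotient of $\mathcal R_j$ has degree at least
$$-a-s_0u\ge-(1+2s_0K'/\theta)\,\ell=:-K_\alpha\ell .$$
Condition (9) persists on a cover of degree $d$, with $d\ell$ in place of $\ell$. So (F7) gives $\mu_{\min}(\mathcal R_j)\ge-K_\alpha\ell$. Finally, $\mathcal R_\alpha$ is a direct summand of $\mathcal R_j$. ∎

## 6. Proof of Theorem A

We may assume that $\mathcal M$ is connected.

### 6.1. Descent

Descent is due to Odaka for his stack; we include the short argument. By Lemma 2.1, $\lambda\in U_{\mathbb R}$ for some finite-dimensional $U\subset\operatorname{Pic}(\mathcal M)_{\mathbb Q}$.

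Let $\rho$ be a one-parameter subgroup of the automorphism group of a closed point. Its weight is a $\mathbb Q$-linear form on $U$. Computing with the torus generated by $T_0$ and $\rho$, the weight of $\lambda$ is $\langle\kappa-\langle\kappa,\xi\rangle\beta(\xi),\rho\rangle$. This vanishes by (1). So $\lambda$ is a real combination of line bundles on which all these weights vanish.

Stabilizers of closed points are reductive, and their component groups have bounded order. They therefore act trivially on a fixed power of each such line bundle. These powers descend to $M$ by [Al, Theorem 10.3]. We write $\lambda$ also for the descended class.

### 6.2. A quasi-affine presentation

Grade $\mathcal R$ by an integral Reeb vector of $T_0$. Choose $j_1$ so that $\mathcal R$ is generated by its part $\mathcal E_1$ of degrees $1,\dots,j_1$. Choose $j_0\ge rnj_1$ so that the relations are generated in degrees at most $j_0$. Let $\mathcal E$ be the part of $\mathcal R$ of degree at most $j_0$.

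Let $Z\to\mathcal M$ be the bundle of frames of $\mathcal N$ and of the $T_0$-weight pieces of $\mathcal E$. Then $\mathcal M=[Z/G]$, where $G$ is a product of general linear groups. Automorphisms act faithfully on frames, so $Z$ is an algebraic space. The map $\psi:Z\to M$ is cohomologically affine, hence affine [Al]. In particular, $Z$ is separated.

**Lemma 6.1.** *There is a quasi-finite $G$-equivariant morphism $h$ from $Z$ to a finite-dimensional representation of $G$. Hence $Z$ is a quasi-affine scheme.*

*Proof.* Let $h$ record two tensors in the given frames:

- the truncated multiplication $\mathcal E\otimes\mathcal E\to\mathcal E$;
- the map $\mathcal E_1^{\otimes rn}\to\mathcal E\otimes\mathcal N$ sending $(f_{il})$ to $\prod_{l=1}^r(df_{1l}\wedge\dots\wedge df_{nl})$, viewed as a section of $\omega^{[r]}(r\Delta)$.

The first tensor determines the graded ring $R$. The second is nonzero, so it then determines the chosen generator $\Omega$ as a rational $r$-canonical form. It thus determines $\Delta=-\frac1r\operatorname{div}\Omega$.

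So $h(z)$ determines the framed cone, and $h$ is quasi-finite by (M2). By Zariski's main theorem, a separated quasi-finite morphism is quasi-affine. ∎

### 6.3. Extending families with a torus action

Let $T\subset G$ be a torus containing $T_0$, and let $G_T$ be its centralizer. Let $Z'\subset Z$ be a $G_T$-stable closed subvariety fixed pointwise by $T$.

The torus $T$ acts fibrewise on the family over $Z'$, commuting with $G_T$. So a morphism $C\to[Z'/G_T]$ gives a family of cones with torus $T$. Its $G_T$-torsor is the frame bundle of $\mathcal N$ and of the $T$-weight pieces of $\mathcal E$.

**Lemma 6.2.** *Let $C^\circ$ be a nonempty open subset of a smooth projective curve $C$, and let $x:C^\circ\to Z'$ be a morphism. After a finite cover of $C$, it extends to a morphism $C\to[Z'/G_T]$.*

*Proof.* Since $M$ is proper, $\psi\circ x$ extends to $C$. Apply semistable reduction for good moduli spaces [AHH, Theorem A.8] at each missing point, and pass to a common Galois cover. We may then assume that, for the local ring $O$ of each missing point, there is $g\in G(k(C))$ with $y=gx\in Z(O)$.

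Choose a cocharacter $\rho$ of $T$ whose centralizer is $G_T$, and let $P_\rho\subset G$ be the associated parabolic subgroup. By the Iwasawa decomposition $G(k(C))=G(O)P_\rho(k(C))$, we may assume $g\in P_\rho(k(C))$. Put
$$g_0=\lim_{t\to0}\rho(t)g\rho(t)^{-1}\in G_T(k(C)).$$
Since $\rho$ fixes $x$, we have $g_0x=\lim_{t\to0}\rho(t)y$.

Write $Z\times_M\operatorname{Spec}O=\operatorname{Spec}\mathcal A$, graded by $\rho$. The limit point is the projection of $\mathcal A$ to its degree zero part, followed by $y:\mathcal A\to O$. So it takes values in $O$, and $g_0x\in Z(O)$. As $Z'$ is closed and $G_T$-stable, $g_0x\in Z'(O)$.

Using these elements $g_0$ as transition functions near the missing points gives the extension. ∎

### 6.4. A Seshadri-type inequality

**Proposition 6.3.** *Let $P\subset M$ be an integral closed subspace of positive dimension. Let $B\to P$ be a birational morphism from a smooth projective variety, and let $H$ be very ample on $B$. There are a point $b\in B$ and a constant $c>0$ such that*
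$$\lambda\cdot\gamma\ge c\,H\cdot\gamma$$
*for every irreducible curve $\gamma\subset B$ through $b$.*

*Proof.* **Step 1: choice of a torus.** Fix a maximal torus $\mathbb D\subset G$. Over each closed point of $P$, choose a point $z$ in the closed $G$-orbit such that a maximal torus $T_z$ of its stabilizer lies in $\mathbb D$.

Since $h$ is quasi-finite, $T_z$ is the identity component of the stabilizer of $h(z)$ in $\mathbb D$. A torus acting linearly has only finitely many stabilizers. Hence a single torus $T$ occurs over a Zariski dense subset of $P$.

Let $\Sigma$ be the union of the $G_T$-orbits of the corresponding points $z$. Let $Z'$ be an irreducible component of $\overline\Sigma$ that dominates $P$. It is fixed pointwise by $T$, it is stable under the connected group $G_T$, and $\Sigma\cap Z'$ is dense in it. By (M1) and (M2), the cone $X_z$ is K-polystable for every $z\in\Sigma$, and $T$ is a maximal torus of its automorphism group.

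**Step 2: choice of a point.** Let $x_0,\dots,x_m$ be a basis of $H^0(B,H)$. The ratios $\phi_i=x_i/x_0$ pull back to $G_T$-invariant rational functions on $Z'$.

By Lemma 6.1, $Z'$ is quasi-affine. So there is a nonzero $q\in\mathcal O(Z')$ such that all $q\phi_i$ are regular. Let $I\subset\mathcal O(Z')$ be the finite-dimensional $G_T$-module generated by $q$. Then $\phi_iI\subset\mathcal O(Z')$, and $T$ acts trivially on $I$.

Choose $z\in\Sigma\cap Z'$ satisfying these nonempty open conditions:

- $q(z)\ne0$;
- $Z'\to P$ is flat at $z$;
- $B\to P$ is an isomorphism near $b:=\psi(z)$, and $x_0(b)\ne0$.

We now apply §4 and §5 to the single cone $X=X_z$.

**Step 3: lifting a curve.** Let $\gamma$ be an irreducible curve through $b$. By flatness, some irreducible curve in $Z'$ through $z$ dominates $\gamma$. Normalize it and apply Lemma 6.2.

We obtain a finite surjection $C\to\gamma$ from a smooth projective curve, and a morphism $C\to[Z'/G_T]$ compatible with the maps to $M$. It defines an $X$-family with $\deg\lambda=\lambda\cdot C$.

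**Step 4: bounding the degree.** Let $\mathcal J$ be the vector bundle on $C$ associated with $I^\vee$. The inclusion $I\to\mathcal O(Z')$ defines a section $s$ of $\mathcal J$, which is nonzero because $q(z)\ne0$.

Multiplication by $\phi_i$ is another equivariant map $I\to\mathcal O(Z')$. So $\phi_is$ is a regular section for every $i$. The $x_i$ have no common zero, so $s$ vanishes along the divisor of $x_0$ on $C$. Therefore
$$H\cdot C\le\mu_{\max}(\mathcal J).\tag{10}$$

The group $G_T$ is reductive and acts faithfully on the fibre of $\mathcal E\oplus\mathcal N$. Hence $I^\vee$ is a direct summand of a fixed finite sum of tensor products of this representation and its dual.

Take $\ell_0>\deg\lambda$, and perform the modification of degree $d$ given by Corollary 4.2. By (9) and Proposition 5.2, all Harder–Narasimhan slopes of $\mathcal E\oplus\mathcal N$ are then bounded in absolute value by $K_1d\ell_0$. The constant $K_1$ depends only on $X_z$, $r$ and the finitely many weights of $\mathcal E$.

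Twisting changes the $G_T$-torsor by a $T$-torsor. It therefore does not change the bundle associated with $I^\vee$. By (F7),
$$d\,\mu_{\max}(\mathcal J)\le K_2\,d\ell_0,$$
with $K_2>0$ independent of $\gamma$ and $\ell_0$. Letting $\ell_0\to\deg\lambda$ and using (10), we get $H\cdot C\le K_2\,\lambda\cdot C$. Dividing by the degree of $C\to\gamma$ proves the proposition. ∎

### 6.5. Conclusion

Applying Proposition 6.3 to curves $P$ shows that $\lambda$ is nef on $M$.

Now let $P$ have dimension $e\ge1$. A model $B\to P$ as in Proposition 6.3 exists by Chow's lemma and resolution of singularities. Let $H$, $b$ and $c$ be as in that proposition.

Given ample divisors $A_1,\dots,A_{e-1}$ on $B$, general members through $b$ of high multiples of the $A_i$ meet in an irreducible curve. Hence
$$\lambda\cdot A_1\cdots A_{e-1}\ge c\,H\cdot A_1\cdots A_{e-1}.$$
By continuity, this holds for all nef real classes $A_i$. Taking each $A_i$ to be $\lambda$ or $H$ gives
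$$\lambda^i\cdot H^{e-i}\ge c\,\lambda^{i-1}\cdot H^{e-i+1}\qquad(1\le i\le e).$$
Thus $\lambda^e\cdot P\ge c^eH^e>0$. By (F6), $\lambda$ is ample, and $M$ is projective. ∎
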